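\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Logarithmic Sobolev inequalities on loop spaces]{Isoperimetry, Holonomy and Logarithmic Sobolev inequalities on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the compact simply connected Riemannian manifolds whose Brownian bridge measure satisfies a logarithmic Sobolev inequality. The inequality is equivalent to the Gaussian isoperimetric inequality, to a P\'olya-Szeg\"o principle, and to a positivity condition on the averages of the curvature along geodesics. For holonomy $SO(n)$, the condition is that the Ricci curvature have positive mean on all long geodesics.
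\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gross' inequality \cite{G1} for the Gaussian measure $\gamma_n$ reads
\begin{equation}
\Ent_{\gamma_n}(f^2)\leq 2\int|\nabla f|^2d\gamma_n, \label{gross}
\end{equation}
where $\Ent(g)=\int g\log g-\int g\,\log\int g$. Behind it lies the isoperimetric inequality of Borell and Sudakov-Tsirelson, $\Per(A)\geq I(\gamma_n(A))$. Here $I=\Phi'\circ\Phi^{-1}$, where $\Phi$ is the normal distribution function, so that
\[
I(t)=I(1-t)\simeq t\Big(\log\frac1t\Big)^{1/2},\qquad 0<t\leq 1/2 .
\]
Mart\'{\i}n and Milman \cite{MM} proved that the isoperimetric inequality is equivalent to several symmetrization inequalities, from which the optimal logarithmic Sobolev embeddings follow. They proposed to take this scheme to other measure spaces, and they singled out (\ref{gross}) as an inequality that is not known to give isoperimetry back. It does so, up to constants, when the curvature is bounded from below (cf. \cite{BL}).

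Dimension free inequalities are meant for infinite dimensional spaces, and the basic nonlinear examples are the spaces of paths and loops in a compact manifold $M$. For paths with a free end point, both the logarithmic Sobolev inequality and Gaussian isoperimetry hold for every $M$ (cf. \cite{AE}, \cite{H1}, \cite{CHL}). Loops are different. Gross \cite{G2} obtained an inequality on loop groups with an added potential term.\footnote{On a group, Gross defines the gradient with a flat connection. Throughout this paper the connection is the Levi-Civita connection.} Aida \cite{A1} and Gong and Ma \cite{GM} obtained such inequalities for general $M$. When $M$ is simply connected, Aida \cite{A2} showed that the Dirichlet form is irreducible. Eberle proved local Poincar\'e inequalities \cite{E2}, but he also constructed a simply connected $M$ for which the global Poincar\'e inequality fails \cite{E1}. For positive Ricci curvature, Chen, Li and Wu \cite{CLW1} obtained a weak Poincar\'e inequality with an explicit rate. These works raise the problem of deciding for which manifolds the inequality holds without a potential (cf. \cite{D2} and the introduction of \cite{CLW2}).

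In this paper we solve that problem. We also show that on loop spaces Gross' inequality does give back isoperimetry.

Let $M$ be a compact simply connected Riemannian manifold without boundary, of dimension $n\geq2$, and let $x,y\in M$. Let $\mu$ be the law of the Brownian bridge $(X_t)_{0\leq t\leq1}$ from $x$ to $y$, and $\E$ its expectation. Based loops correspond to $x=y$. Let $U_t:\R^n\to T_{X_t}M$ be the stochastic parallel transport of an orthonormal frame $U_0$. For a cylinder function $F=f(X_{t_1},\dots,X_{t_r})$, with $f$ smooth and $0<t_i<1$, put
\[
D_hF=\sum_i\langle\nabla_if,U_{t_i}h_{t_i}\rangle,\qquad
|DF|=\sup\Big\{D_hF:\ h_0=h_1=0,\ \int_0^1|h'|^2\leq1\Big\}.
\]
The perimeter $\Per(A)$ of a Borel set of paths is the infimum of $\liminf\E|DF_j|$ over all sequences of cylinder functions with $F_j\to\chi_A$ in $L^1(\mu)$. We write $F^\circ$ for the non-increasing function on $(\R,\gamma_1)$ that has the same law as $F$. As usual, $g^\ast$ is the decreasing rearrangement of $|g|$, and $g^{\ast\ast}(t)=\frac1t\int_0^tg^\ast$.

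The answer involves the holonomy bundle $P$, the set of all frames obtained from $U_0$ by parallel transport. Its structure group is the holonomy group $G$. A vector $e\in\R^n$ defines a vector field $H_e$ on $P$, whose flow carries a frame $U$ in parallel along the geodesic with initial velocity $Ue$. Let $R_U$ be the curvature tensor read in the frame $U$.

\begin{theorem}\label{main}
The following statements are equivalent. The constants $c,C>0$ may depend on $M$, $x$ and $y$.

(i) Isoperimetric inequality: for every Borel set $A$,
\[
\Per(A)\geq c\,I(\mu(A)).
\]

(ii) P\'olya-Szeg\"o principle: for every cylinder function $F$, the function $F^\circ$ is Lipschitz and
\[
c\,|(F^\circ)'|^{\ast\ast}(t)\leq|DF|^{\ast\ast}(t),\qquad 0<t<1.
\]

(iii) Gross' inequality: for every cylinder function $F$,
\[
\Ent_\mu(F^2)\leq C\,\E|DF|^2 .
\]

(iv) Defective inequality: for every cylinder function $F$,
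\[
\Ent_\mu(F^2)\leq C\,\E|DF|^2+C\,\E F^2 .
\]

(v) Curvature condition: for every unit vector $e\in\R^n$ and every probability measure $m$ on $P$ invariant under the flow of $H_e$, the symmetric matrix
\[
\mathcal J_m=\int_PR_U(\,\cdot\,,e)e\;dm(U)
\]
has a positive eigenvalue.
\end{theorem}

In particular, the validity of (i)--(iv) does not depend on the end points. By scaling, it does not depend on the lifetime of the bridge either. Our proof gives no explicit constants.

Condition (v) can be made concrete. By the theorems of de Rham and Berger, $M$ is a product of manifolds each of which has full orthogonal holonomy, has full unitary holonomy, or is Einstein (cf. \cite[Chapter 10]{Be}). The next result therefore covers every case.

\begin{theorem}\label{holo}
(a) A Riemannian product satisfies (v) if and only if each factor does.

(b) If $G=SO(n)$, then (v) holds if and only if there is $L>0$ such that
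\begin{equation}
\int_0^L\Ric(\dot c,\dot c)\,ds>0\quad\text{for every unit speed geodesic }c. \label{meanric}
\end{equation}
This condition is sufficient whatever the holonomy.

(c) If $G=U(n/2)$, and $\mathrm{Hol}$ denotes the holomorphic sectional curvature, then (v) holds if and only if every invariant probability measure $m$ of the geodesic flow satisfies
\[
\int\mathrm{Hol}\;dm>0\qquad\text{or}\qquad\int(\Ric-\mathrm{Hol})\,dm>0 .
\]
This condition is sufficient whenever $M$ is K\"ahler.

(d) Condition (v) forces the total scalar curvature to be positive. Thus an Einstein manifold satisfies (v) if and only if its Einstein constant is positive.
\end{theorem}

Here are some examples. Condition (\ref{meanric}) is open, and it holds for a convex surface whose curvature vanishes at just one point. Hence (i)--(iv) hold for some surfaces with regions of negative curvature. They fail for a convex surface whose curvature vanishes along a closed geodesic. They hold for every K\"ahler metric of positive holomorphic sectional curvature, with no assumption on $\Ric$, and they fail for every Ricci flat metric. Finally, multiply the length of the Hopf fibres of the round $S^3$ by $t$. Then $\Ric(\dot c,\dot c)$ is constant on geodesics, and $\Ric$ has eigenvalues $2t^2$ and $4-2t^2$. The inequalities hold exactly when $t<\sqrt2$.

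Through (ii), the Gaussian theory of \cite{MM} carries over to loops.

\begin{corollary}\label{cor}
Assume (v). Then every cylinder function $F\geq0$ satisfies
\[
F^{\ast\ast}(t)-F^\ast(t)\leq C\frac{t}{I(t)}|DF|^{\ast\ast}(t).
\]
Moreover, every inequality $\|f-\int f\|_{\mathcal Y}\leq C\|f'\|_{\mathcal X}$ between rearrangement invariant spaces that holds for Lipschitz functions on $(\R,\gamma_1)$ also holds for $\mu$. In particular, for $1\leq p<\infty$,
\[
\int_0^1(F-\E F)^\ast(s)^p\Big(\log\frac1s\Big)^{p/2}ds\leq C_p\,\E|DF|^p .
\]
\end{corollary}

Let us indicate the two main ideas. If a small set has too little perimeter, then the bridge conditioned on that set has a large drift which is nearly parallel, so it runs along a long approximate geodesic. A second variation argument, in the spirit of Synge and Myers, shows that (v) excludes this.

Conversely, if (v) fails we use holonomy to join geodesic arcs into a long curve that samples $m$, and we place a nearly Gaussian measure around the curve. On slowly varying perturbations its covariance is matched to $\mathcal J_m$. Rapidly varying perturbations, including those that detect conjugate points, are suppressed, and this costs little energy.

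Sections \ref{small} and \ref{middle} prove $(v)\Rightarrow(i)$, Section \ref{symm} proves $(i)\Rightarrow(ii)\Rightarrow(iii)$, and Section \ref{nec} proves $(iv)\Rightarrow(v)$. The implication $(iii)\Rightarrow(iv)$ is trivial.

\section{Frames and Brownian bridges}

\subsection{Holonomy}

Our convention is $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$, so that $\Ric v=\sum_iR(v,e_i)e_i$. Since $M$ is simply connected, $G$ is compact and connected, and $P$ is a compact manifold. We write $\mathfrak g$ for the Lie algebra of $G$ and $\Theta_w$ for the time one map of $H_w$. Changing $U_0$ replaces $P$ by a right translate, so (v) depends on $M$ only. We shall use it in a dual form.

\begin{lemma}\label{dual}
Assume (v). There are $\kappa>0$ and finitely many pairs $(\Sigma,\varphi)$, with $\Sigma$ a positive semidefinite matrix of trace one and $\varphi\in C^\infty(P)$, such that for each $w\in\R^n$ one of the pairs satisfies
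\begin{equation}
\tr\big(\Sigma\,R_U(\cdot,w)w\big)+|w|\,H_w\varphi(U)\geq\kappa|w|^2,\qquad U\in P. \label{sub}
\end{equation}
\end{lemma}

\begin{proof}
Fix a unit vector $e$. The invariant probability measures form a compact convex set. By the minimax theorem there is $\Sigma$ such that $r(U)=\tr(\Sigma R_U(\cdot,e)e)$ has positive integral for all of them. Weak limits of averages over longer and longer orbit segments are invariant. Hence, for some $L$, the function $r_L=\frac1L\int_0^Lr\circ\Theta_{se}\,ds$ is positive on $P$. If $\varphi=\int_0^L(1-s/L)\,r\circ\Theta_{se}\,ds$, then $r+H_e\varphi=r_L$. The same pair works for unit vectors near $e$. We conclude by compactness of the sphere and homogeneity.
\end{proof}

\subsection{The heat kernel}

Let $p_t$ be the heat kernel of $\Delta/2$ and $d$ the distance. For $0<t\leq1$ we have (cf. \cite[Chapter 5]{H2}, \cite{CLW2})
\begin{equation}
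p_t\leq Ct^{-n/2}e^{-d^2/3t},\qquad|\nabla\log p_t|\leq C/t,\qquad|\nabla^2\log p_t|\leq C/t^2. \label{glob}
\end{equation}
In a fixed neighborhood of the diagonal,
\begin{equation}
p_t=(2\pi t)^{-n/2}e^{-d^2/2t}\big(\vartheta_0+t\vartheta_1+O(t^2)\big), \label{loc}
\end{equation}
and the remainder estimate also holds for space derivatives (cf. \cite[Theorem 1.1]{Lu}). The coefficients are smooth, and $\vartheta_0=1+O(d^2)$.

The same theorem applies to the connection Laplacian on $TM$. Its heat kernel is $p_t$ times the mean of the parallel transport along the bridge (cf. \cite[Chapter 7]{H2}). Its leading coefficient is $\vartheta_0$ times the transport along the short geodesic, and its next coefficient equals $\vartheta_1\Id$ on the diagonal (cf. \cite[Section 2.5]{BGV}). Let $\mathcal N$ be the rotation obtained by transport along a bridge of lifetime $t$ between nearby points, and back along the geodesic. Dividing the two expansions gives
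\begin{equation}
|\E\mathcal N-\Id|\leq Ct(d+t),\qquad\E|\mathcal N-\Id|^2\leq Ct(d+t). \label{noise}
\end{equation}
The second bound follows from the first, since $|\mathcal N-\Id|_{HS}^2=2\tr(\Id-\mathcal N)$.

\subsection{Integration by parts}

In this subsection the bridge has lifetime $T\leq1$. Let $(\mathcal F_t)$ be its filtration and $b$ its antidevelopment. Write $R_t$, $\Ric_t$ for the curvature in the frame $U_t$, and $d_t=d(X_t,y)$. Let $\beta_t$ and $\mathcal A_t$ be the gradient and the Hessian of $\log p_{T-t}(\cdot,y)$ in that frame. There is a Brownian motion $W$ such that, for $t<T$,
\begin{equation}
db=dW+\beta\,dt,\qquad d\beta=\mathcal A\,dW+\tfrac12\Ric_t\beta\,dt. \label{bridge}
\end{equation}
The second equation follows from the formulas of It\^o and Bochner. Time reversal exchanges $x$ and $y$ and inverts parallel transport, so it preserves $|DF|$.

Let $F$ be a cylinder function and let $s<T$ be larger than all its times. Let $h$ be adapted, with $h_0=0$ and $\int_0^s|h'|^2$ bounded. Bismut's variation is
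\[
b^\epsilon=\int e^{-\epsilon q}\,db+\epsilon\int\big(h'+\tfrac12\Ric_th\big)dt,\qquad q_t=\int_0^tR_r(\circ db_r,h_r).
\]
Under the Wiener measure, the development of $b^\epsilon$ has derivative $U_th_t$ at $\epsilon=0$ (cf. \cite{Bi}, \cite{D1}, \cite[Section 4]{CLW2}). Girsanov's theorem, applied to $F\,p_{T-s}(X_s,y)$, then gives the standard formula $\E D_hF=\E[F\delta_s(h)]$, where
\begin{equation}
\begin{split}
\delta_s(h)&=\int_0^s\langle h'+\tfrac12\Ric_th,db\rangle-\langle h_s,\beta_s\rangle\\
&=\int_0^s\langle h'+\tfrac12\Ric_th-\mathcal Ah,dW\rangle .
\end{split}\label{div}
\end{equation}
The two expressions agree by (\ref{bridge}). Extending $h$ linearly to $h_T=0$, we obtain
\begin{equation}
|\E[F\delta_s(h)]|\leq\E\big[\|h\|_s|DF|\big],\qquad\|h\|_s^2:=\int_0^s|h'|^2+\frac{|h_s|^2}{T-s}. \label{ibp}
\end{equation}
If $g=h'+h/(T-t)$, then $|g|^2=|h'|^2+(|h|^2/(T-t))'$. Therefore
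\begin{equation}
\|h\|_s=\|g\|_{L^2(0,s)},\qquad\|h/(T-t)\|_{L^2(0,s)}\leq2\|g\|_{L^2(0,s)}. \label{hardy}
\end{equation}

Suppose in addition that $h'$ is bounded and $h_s=0$. Put
\[
\xi=\int_0^s\langle h',db\rangle,\qquad\zeta=\frac12\int_0^s\langle\Ric_th,db\rangle .
\]
The derivative of $\xi(b^\epsilon)$ at $\epsilon=0$, when $h$ is unaffected by the variation, is
\[
\dot\xi=\int_0^s\big\langle h',(h'+\tfrac12\Ric_th)\,dt-q\,db\big\rangle .
\]
This is the case if $h=\phi w$, where $w$ is bounded and $\mathcal F_{t_0}$-measurable, and $\phi$ is deterministic and vanishes on $[0,t_0]$. For such $h$, and for smooth $\theta$ bounded with its derivatives, the same argument with the extra factor $\theta(\xi)$ gives
\begin{equation}
\E[\theta(\xi)D_hF]+\E[F\theta'(\xi)\dot\xi]=\E[F\theta(\xi)(\xi+\zeta)]. \label{ibp2}
\end{equation}

Finally, for an adapted process $k$ we denote by $k^\Lambda$ the process that equals $k$ until $\int_0^t|k|^2$ reaches $\Lambda^2$, and vanishes afterwards.

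\section{The curvature condition implies isoperimetry for small sets}\label{small}

\begin{proposition}\label{propsmall}
Assume (v). Let $F$ run through a sequence of cylinder functions with $0<F\leq1$ and $a=\E F\to0$, and put $K=\log(1/a)$. If $\E|DF|=o(a\sqrt K)$, then $\Ent_\mu(F)=o(aK)$.
\end{proposition}

\begin{proof}
We describe $\nu=F\mu/a$ by its drift, following F\"ollmer \cite{Fo}. Choose $s\in[3/4,1)$ larger than the times of $F$. No constant below depends on $s$. Write $M_t=\E[F|\mathcal F_t]/a$ and $dM=M\langle v,dW\rangle$, so that $v=0$ after time $s$. Under $\nu$,
\[
db=d\widetilde W+u\,dt,\qquad u=\beta+v,
\]
with $\widetilde W$ a Brownian motion, and
\[
\log M_t=\int_0^t\langle v,d\widetilde W\rangle+\frac12\int_0^t|v|^2\leq K .
\]
Thus the relative entropy of $\nu$ on $\mathcal F_t$ is $\frac12\E_\nu\int_0^t|v|^2\leq K$. The last display, It\^o's isometry and the boundedness of $\beta$ on $[0,3/4]$ give
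\begin{equation}
\E_\nu\Big(\int_0^s|v|^2\Big)^2+\E_\nu\Big(\int_0^{3/4}|u|^2\Big)^2\leq CK^2. \label{mom}
\end{equation}

Choose $\Lambda$ with $\Lambda/\sqrt K\to\infty$ and $\Lambda\,\E|DF|=o(aK)$. By (\ref{ibp}),
\begin{equation}
\E_\nu\delta_s(h)=o(K)\qquad\text{whenever }\|h\|_s\leq C\Lambda. \label{crit}
\end{equation}
Truncation at level $\Lambda$ is harmless: if $\E_\nu(\int|k|^2)^2=O(K^2)$, then
\begin{equation}
\E_\nu\int|k-k^\Lambda|^2\leq\Lambda^{-2}\E_\nu\Big(\int|k|^2\Big)^2=o(K). \label{trunc}
\end{equation}

\textbf{Step 1. The drift is nearly constant on short intervals.}
Let $Q'=-\frac12\Ric_tQ$, $Q_0=\Id$, and put
\[
Y=4\int_{1/2}^{3/4}Q_t^\top u_t\,dt,\qquad Y_t=\E_\nu[Y|\mathcal F_t],\qquad k=(Q^\top u-Y_t)\chi_{[0,1/2]}.
\]
Take $h=Qg$, where $g_0=0$, $g'=k^\Lambda$ on $[0,1/2]$, $g'=-4g_{1/2}$ on $[1/2,3/4]$, and $g=0$ afterwards. Then $h'+\frac12\Ric_th=Qg'$ and $\|h\|_s\leq C\Lambda$. Moreover,
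\[
\E_\nu\delta_s(h)=\E_\nu\int_0^{1/2}\langle k^\Lambda,Q^\top u-Y\rangle dt=\E_\nu\int|k^\Lambda|^2 .
\]
By (\ref{mom})--(\ref{trunc}), $\E_\nu\int|k|^2=o(K)$.

Divide $[0,1/2]$ into intervals $J=[t_0,t_0+\varepsilon]$ of a fixed length, and put $w_J=(Q_{t_0}^\top)^{-1}Y_{t_0}$. The martingale $Y_t$ has orthogonal increments, $\E_\nu|Y|^2\leq CK$, and $Q^{-1}$ is Lipschitz in time. Writing $\|\cdot\|_J$ for the norm of $L^2(J)$, we get
\begin{equation}
\sum_J\E_\nu\|u-w_J\|_J^2\leq C\varepsilon K+o(K). \label{const}
\end{equation}
Here and in Step 2, $C$ is independent of $\varepsilon$, while the $O$ and $o$ terms may depend on it.

\textbf{Step 2. Second variation.}
Fix $J$ and write $w=w_J$. Let $(\Sigma,\varphi)$ be the first pair in Lemma \ref{dual} that satisfies (\ref{sub}) for $w$. This choice is $\mathcal F_{t_0}$-measurable. Put $\phi(t)=\chi_J(t)\sin(\pi(t-t_0)/\varepsilon)$. We apply (\ref{ibp2}) to the fields $h_i=\phi\,\Sigma^{1/2}e_i$, with $\theta(t)=\Lambda\tanh(t/\Lambda)$.

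Substitute $db=d\widetilde W+u\,dt$ in the formula for $\dot\xi_i$. The process $q$ equals $\int R_r(u_r,h_i)dr$ plus a process whose supremum has bounded moments of all orders. By (\ref{mom}), the terms of $\dot\xi_i$ containing at most one factor $u$ are $O(\sqrt K)$ in $L^2(\nu)$, and the remaining term is $O(K)$ in $L^2(\nu)$. The remaining terms add up to
\[
\mathcal Q=\int_J\phi'(t)\int_{t_0}^t\phi(r)\tr\big(\Sigma R_r(\cdot,u_r)u_t\big)\,dr\,dt .
\]
Since $\E_\nu\xi_i^2=O(K)=o(\Lambda^2)$, we have $\theta'(\xi_i)\to1$ in $L^2(\nu)$. Furthermore,
\[
\theta(\xi_i)(\xi_i+\zeta_i)\geq\theta(\xi_i)^2+\theta(\xi_i)\zeta_i\geq-\zeta_i^2/4,\qquad
\E_\nu\zeta_i^2\leq C+C\varepsilon\E_\nu\|u\|_J^2 .
\]
The first term of (\ref{ibp2}) is $o(aK)$, because $|\theta|\leq\Lambda$. Hence
\begin{equation}
\E_\nu\mathcal Q\geq-C\varepsilon\,\E_\nu\|u\|_J^2-o(K). \label{lower}
\end{equation}

For an upper bound, replace $u$ by $w$ in $\mathcal Q$. As $|\phi'|\leq\pi/\varepsilon$, the error is at most
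\[
C\big(\sqrt\varepsilon\,|w|\,\|u-w\|_J+\|u-w\|_J^2\big).
\]
Integrating first in $t$ and using (\ref{sub}), we see that what is left equals
\[
-\int_J\phi^2\tr\big(\Sigma R_r(\cdot,w)w\big)dr\leq-\frac{\kappa\varepsilon}2|w|^2+|w|\int_J\phi^2H_w\varphi(U_r)\,dr .
\]
It\^o's formula for $\phi^2\varphi(U)$ shows that $\int_J\phi^2H_{u_r}\varphi(U_r)dr$ is $O(1)$ in $L^2(\nu)$. Thus the last term is at most $C\sqrt\varepsilon|w|\,\|u-w\|_J$ plus a variable of mean $O(\sqrt K)$. Young's inequality and $\|u\|_J^2\leq2\varepsilon|w|^2+2\|u-w\|_J^2$ now yield
\[
\E_\nu\mathcal Q\leq-\frac\kappa8\E_\nu\|u\|_J^2+C\,\E_\nu\|u-w\|_J^2+o(K).
\]
Compare with (\ref{lower}), sum over $J$, and use (\ref{const}). This gives $\E_\nu\int_0^{1/2}|u|^2\leq C\varepsilon K+o(K)$. Since $\varepsilon$ is arbitrarily small,
\begin{equation}
\E_\nu\int_0^{1/2}|v|^2=o(K). \label{half}
\end{equation}
The same argument applies to the reversed bridge. Therefore the relative entropy $\mathcal H$ of $\nu$ on $\mathcal G=\sigma(X_t:t\geq1/2)$ is also $o(K)$.

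\textbf{Step 3. Joining the two halves.}
We use the identity that underlies the Clark-Ocone formula of Gong and Ma \cite{GM}. Let now $k=(v\chi_{[1/2,s]})^\Lambda$ and $h_t=(1-t)\int_0^tk_r(1-r)^{-1}dr$. By (\ref{hardy}), $\|h\|_s\leq\Lambda$. Integration by parts in the first line of (\ref{div}) gives
\[
\delta_s(h)=\int\langle k,dW\rangle-\int_{1/2}^s\langle k_t,Z_t\rangle dt,
\]
where
\[
(1-t)Z_t=\int_t^s\Big(\Id-\frac{1-r}2\Ric_r\Big)db_r+(1-s)\beta_s-(1-t)\beta_t .
\]
Since $\E_\nu\int\langle k,dW\rangle=\E_\nu\int|k|^2$, we deduce from (\ref{crit}) and (\ref{trunc}) that
\begin{equation}
\E_\nu\int_{1/2}^s|v|^2\leq\E_\nu\int_{1/2}^s|Z_t|^2dt+o(K). \label{second}
\end{equation}

Changing the frame $U_{1/2}$ only rotates $Z_t$, so $|Z_t|$ is $\mathcal G$-measurable. On the right of (\ref{second}) we may therefore replace $\nu$ by $\nu'=\E[F|\mathcal G]\mu/a$. The density of $\nu'$ is again a positive cylinder function. Its drift $\beta+v'$ satisfies $\E_{\nu'}\int|v'|^2=2\mathcal H$.

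Put $\rho_t=1-t+d_t^2$. Take a smooth vector field equal to $\nabla d(\cdot,y)^2/2$ near $y$, and let $\Xi_t$ be its value at $X_t$ in the frame $U_t$. By It\^o's formula, (\ref{glob}) and (\ref{loc}),
\[
d\Xi=(\Id+O(d_t^2))\,db+O(1)\,dt,\qquad|(1-t)\beta_t+\Xi_t|\leq C\rho_t .
\]
Consequently
\[
(1-t)Z_t=\int_t^sO(\rho_r)\,db_r+O(\rho_s+\rho_t),
\]
where the integrand is adapted and does not depend on $t$. We use It\^o's isometry for the martingale part, and Hardy's inequality together with $|\beta_r|\leq C/(1-r)$ for the drift. The result is
\begin{equation}
\E_{\nu'}\int_{1/2}^s|Z_t|^2dt\leq C\Big(\mathcal H+\frac{\E_{\nu'}\rho_s^2}{1-s}+\int_{1/2}^1\frac{\E_{\nu'}\rho_t^2}{(1-t)^2}dt\Big). \label{Z}
\end{equation}

To estimate $\rho$ we reverse time again. Under $\nu'$ the reversed process starts at $y$. On $[0,1/2]$ its drift is a bounded process plus a process $\hat v$ with $\E_{\nu'}\int|\hat v|^2\leq2\mathcal H$. It\^o's formula for an embedding of $M$ in a Euclidean space gives
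\[
d_{1-t}\leq C\Big(|\mathcal M_t|+t+\int_0^t|\hat v|\Big),
\]
where $\mathcal M$ is a martingale with $\E_{\nu'}|\mathcal M_t|^4\leq Ct^2$. Since $d$ is bounded, it follows that
\[
\E_{\nu'}\rho_{1-t}^2\leq Ct^2+C\,\E_{\nu'}\Big(\int_0^t|\hat v|\Big)^2 .
\]
By the inequalities of Cauchy-Schwarz and Hardy, (\ref{Z}) is at most $C(1+\mathcal H)=o(K)$. Together with (\ref{half}) and (\ref{second}), this gives $\Ent_\mu(F)/a=\frac12\E_\nu\int_0^s|v|^2=o(K)$.
\end{proof}

In the definition of $\Per(A)$ we may assume $0<F_j\leq1$, by composing with smooth contractions. Then $\Ent_\mu(F_j)\to\mu(A)\log(1/\mu(A))$. Proposition \ref{propsmall} and a diagonal choice show that there are $a_0,c>0$ such that
\begin{equation}
\Per(A)\geq c\,I(\mu(A))\qquad\text{if }\mu(A)\leq a_0. \label{smallsets}
\end{equation}
The same holds for the complements of these sets.

\section{Sets of intermediate measure}\label{middle}

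Here only simple connectivity matters. The following is an $L^1$ counterpart of Aida's irreducibility theorem \cite{A2}.

\begin{proposition}\label{propmid}
If $F$ runs through a sequence of cylinder functions with $0\leq F\leq1$ and $\E|DF|\to0$, then $\Var F\to0$.
\end{proposition}

It implies that $\Per(A)$ is bounded away from zero when $a_0\leq\mu(A)\leq1-a_0$. In view of (\ref{smallsets}), this completes the proof of $\mathbf{(v)\Rightarrow(i)}$. We cut the path into short bridges, as in \cite{E2} and \cite{CLW1}; the latter paper contains an $L^2$ version of the next lemma.

\begin{lemma}\label{short}
There are $r,T_0,c,C>0$ such that, for every bridge of lifetime $T\leq T_0$ between points at distance at most $r$, and every cylinder function $0\leq F\leq1$,
\[
\E|F-\E F|\leq C_T\,\E|DF|+Ce^{-c/T},
\]
where $C_T$ depends only on $M$ and $T$.
\end{lemma}

\begin{proof}
Write $F-\E F=\int_0^s\langle k,dW\rangle$. Since $\E[\int_t^s|k|^2\,|\mathcal F_t]\leq1$, the $j$-th moment of $\int|k|^2$ is at most $j!$. With $\Lambda=T^{-1/2}$ we get $\E\int|k-k^\Lambda|^2\leq Ce^{-1/2T}$.

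Let $\mathcal B_t=\mathcal A_t+(T-t)^{-1}\Id-\frac12\Ric_t$. By (\ref{loc}) we can fix $r_0$ and $T_0$ so that $|\mathcal B_t|\leq\frac1{4(T-t)}$ when $d_t\leq r_0$. Solve
\[
h'+\frac h{T-t}=k^\Lambda+\chi_{\{d_t\leq r_0\}}\mathcal Bh,\qquad h_0=0 .
\]
By (\ref{hardy}), $\|h\|_s\leq\Lambda+\frac12\|h\|_s$. Hence $\|h\|_s\leq2\Lambda$ and $|h|\leq2$. By (\ref{div}),
\[
\delta_s(h)=\int_0^s\langle k^\Lambda-\chi_{\{d_t>r_0\}}\mathcal Bh,dW\rangle .
\]
Now (\ref{ibp}) and (\ref{glob}) give
\[
\Var F\leq2\Lambda\E|DF|+Ce^{-1/2T}+C\Big(\int_0^T\frac{\mu(d_t>r_0)}{(T-t)^4}dt\Big)^{1/2}.
\]
Take $r=r_0/2$. If $x',y'$ are the end points, then
\[
\mu(d_t>r_0)\leq\frac{\sup_{d(z,y')>r_0}p_{T-t}(z,y')}{p_T(x',y')}\leq Ce^{-r_0^2/8(T-t)} .
\]
Thus $\Var F\leq2\Lambda\E|DF|+Ce^{-c/T}$. We finish by using $\sqrt{\alpha+\epsilon}\leq\sqrt\epsilon+\alpha/\sqrt\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmid}]
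Fix a large $N$. In this proof, $o(1)$ refers to the sequence $F$, with $N$ fixed. Let $Z=(X_{i/N})_{0<i<N}$ and $f(Z)=\E[F|Z]$. Let $f_i$ be the conditional expectation of $F$ given all the coordinates of $Z$ except the $i$-th.

Partition $M$ into cells of diameter at most $N^{-2}$ and volume at least $cN^{-2n}$. A \emph{box} is a product of $N-1$ cells. By (\ref{glob}), the density of $Z$ varies on each box by a factor bounded independently of $N$. Call a box \emph{good} if all its points satisfy $d(z_i,z_{i+1})\leq r_1$ for $0\leq i<N$, where $z_0=x$, $z_N=y$, and $r_1\leq r/2$ is a small constant.

Given the path outside a time interval, the path inside is a bridge, and the corresponding gradient of $F$ is at most $|DF|$. Given $Z$, the $N$ pieces of the path are independent. Applying Lemma \ref{short} to each piece, we obtain
\begin{equation}
\E\big[|F-f(Z)|;\ Z\text{ lies in a good box}\big]\leq CNe^{-cN}+o(1). \label{skel}
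\end{equation}

Next apply the lemma on $[(i-1)/N,(i+1)/N]$. If $d(z_{i-1},z_{i+1})\leq r$, the conditional mean of $|f-f_i|$, given the other coordinates, is at most $Ce^{-cN}$ plus a function whose integral is $o(1)$. On a good box the conditional density of $Z_i$ is at least $c\,e^{-r_1^2N}$, by (\ref{loc}). So if $r_1$ is small, the average of $|f-f_i|$ over any good box, with respect to volume, is at most $Ce^{-c'N}+o(1)$.

A \emph{move} passes from one good box to another that differs from it in at most the $i$-th cell, and resamples the $i$-th coordinate uniformly. It takes a uniform point to a uniform point and leaves $f_i$ unchanged. Hence it changes $f$ by at most $Ce^{-c'N}+o(1)$ in mean. Call two good boxes \emph{linked} if at most $N^2$ moves join them. After $N-1$ further moves all coordinates have been resampled. Thus independent uniform points $z,z'$ of linked boxes satisfy
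\[
\E|f(z)-f(z')|\leq CN^2e^{-c'N}+o(1).
\]
Together with (\ref{skel}), this gives for two independent bridges
\[
\E|F(X)-F(X')|\leq CN^2e^{-c'N}+q_N+o(1),
\]
where $q_N$ is the probability that their boxes are not good and linked.

Any two continuous paths from $x$ to $y$ are homotopic. By uniform continuity, they are joined by a finite chain of paths, say $L$ of them, in which consecutive paths are within $r_1/4$. For large $N$, changing one coordinate at a time along this chain links the two boxes in at most $LN\leq N^2$ moves. By dominated convergence $q_N\to0$, and the proposition follows.
\end{proof}

\section{From isoperimetry to symmetrization and Gross' inequality}\label{symm}

This section follows the truncation method of \cite{MM}.

$\mathbf{(i)\Rightarrow(ii)}$ Let $\theta_\epsilon$ be the distribution function of a smooth probability density supported in $(0,\epsilon)$. Then $\theta_\epsilon(F-t)\to\chi_{\{F>t\}}$. By (i) and Fatou's lemma,
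\[
c\int_{t_1}^{t_2}I(\mu(F>t))\,dt\leq\E\big[|DF|;\ t_1<F<t_2\big].
\]
Let $\phi=F^\circ\circ\Phi^{-1}$ and $g(s)=\E[\,|DF|\mid F=\phi(s)]$. For $s<s'$, the choice $t_1=\phi(s')$, $t_2=\phi(s)$ gives
\[
c\,(\phi(s)-\phi(s'))\min_{[s,s']}I\leq\int_s^{s'}g .
\]
So $\phi$ is locally Lipschitz, and $cI|\phi'|\leq g$ almost everywhere. Now $|(F^\circ)'|=(I|\phi'|)\circ\Phi$, the function $g$ is bounded, and $g^{\ast\ast}\leq|DF|^{\ast\ast}$. This proves (ii).

$\mathbf{(ii)\Rightarrow(iii)}$ By the Hardy-Littlewood-P\'olya principle,
\begin{equation}
c\,\|(F^\circ)'\|_{\mathcal X}\leq\|\,|DF|\,\|_{\mathcal X} \label{ri}
\end{equation}
for every rearrangement invariant norm. Take $\mathcal X=L^2$ and apply (\ref{gross}) to $F^\circ$.

\begin{proof}[Proof of Corollary \ref{cor}]
If $F\geq0$, then $F^\ast=\phi$ and $F^{\ast\ast}(t)-F^\ast(t)=\frac1t\int_0^ts|\phi'(s)|ds$. Since $s/I(s)$ increases, the first assertion follows from (ii). The second follows from (\ref{ri}). The last is the case given by \cite[Corollary 1]{MM}.
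\end{proof}

\section{Gross' inequality implies the curvature condition}\label{nec}

We prove $\mathbf{(iv)\Rightarrow(v)}$. Suppose that $\mathcal J=\mathcal J_m\leq0$ for some $e$ and $m$. We shall construct cylinder functions with $\E F^2=1$, entropy at least $(\frac12+o(1))\ell^2$, and energy an arbitrarily small fraction of $\ell^2$, where $\ell\to\infty$.

\subsection{The averaged curvature}\label{alg}

In the de Rham decomposition of $M$, the bundle $P$, the group $G$, the flows and the curvature all split. Choose an irreducible factor in which $e$ has a nonzero component. Replace $e$ by this component, normalized, and $m$ by its marginal on that factor times point masses. We still have $\mathcal J\leq0$, and now $e$ lies in the subspace $\mathcal V\subset\R^n$ of one factor.

That factor is not symmetric, because compact simply connected symmetric spaces have $\Ric>0$. By the Berger-Simons theorem \cite{Si}, its holonomy group is transitive on the unit sphere of $\mathcal V$. Hence $\mathfrak ge=\mathcal V\cap e^\perp$.

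Let $\bar R=\int R_U\,dm$, with Ricci tensor $\overline{\Ric}$. Let $(e_\alpha)$ be an orthonormal eigenbasis of $\mathcal J$, and put
\[
a=\sum_{\mathcal Je_\alpha=0}\bar R(e,e_\alpha)e_\alpha .
\]
Then $a\in\mathcal V$, and $\langle a,e\rangle=0$ by the symmetries of $\bar R$. So we can choose $\Gamma\in\mathfrak g$ with $\Gamma e=a/2$.

Fix $\delta>0$ and define
\[
\omega=(\delta^2\Id-\mathcal J)^{1/2}\geq\delta\,\Id,\qquad\sigma(w)=\bar R(e,\omega^{-1}w)\in\mathfrak{so}(n).
\]
Since $\bar R(e,w)e=-\mathcal Jw$, we have
\begin{equation}
\sigma(w)e=\omega w-\delta^2\omega^{-1}w,\qquad\sum_\alpha\sigma(e_\alpha)^2e=\overline{\Ric}\,e-a_\delta, \label{match}
\end{equation}
where $a_\delta=\sum_\alpha\bar R(e,e_\alpha)\,\delta^2\omega^{-2}e_\alpha$. Note that $a_\delta\to a$ as $\delta\to0$.

Until the end of the proof $\delta$ is fixed, and constants may depend on it. We let an integer $k$ tend to infinity and set
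\[
\ell=k^{11},\qquad N=k^{17},\qquad\tau=1/N,\qquad\eta=\ell\tau=k^{-6},\qquad\lambda=k^2 .
\]
These will be the length of a curve, the number of time steps, the duration and the length of a step, and a stiffness parameter.

\subsection{A long curve}

\begin{lemma}\label{curve}
For large $k$ there is a smooth curve $V:[0,\infty)\to P$ such that $V(0)=U_0$, $V(\ell)$ lies over $y$, and $V(s)e^{-s\Gamma/\ell}$ is horizontal. Let $v(s)$ be the velocity of its base curve in the frame $V(s)$. Then $v$ and each of its derivatives are bounded independently of $k$, and for every continuous $\Psi$,
\begin{equation}
\frac1k\int_s^{s+k}\Psi(V,v)\longrightarrow\int_P\Psi(U,e)\,dm(U)\quad\text{uniformly in }s. \label{equi}
\end{equation}
\end{lemma}

\begin{proof}
By the orbit theorem \cite{Su}, the orbit of $U_0$ under the maps $\Theta_w$ contains every horizontal curve from $U_0$, so it is $P$. The sets reached by at most $r$ maps with $|w|\leq1$ are compact, and by Baire's theorem one of them has interior. By compactness, there is a fixed $r$ such that any two frames of $P$ are joined by $r$ horizontal geodesic arcs of length at most one.

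Traverse each arc in unit time, with a fixed smooth speed profile that vanishes near the ends, and multiply on the right by $e^{s\Gamma/\ell}$. By aiming at $U'e^{-r\Gamma/\ell}$, we can steer in this way from any frame to any frame $U'$ in time $r$.

Since $m$ is invariant, for each $L$ there are frames $U^1,\dots,U^q$ such that the uniform measure on the segments $\Theta_{se}U^i$, $0\leq s\leq L$, is within $1/L$ of $m$ in a fixed metric for weak convergence. Traverse these segments cyclically, at unit speed except for a bounded time at each end, again with the factor $e^{s\Gamma/\ell}$, where $s$ is counted from the start of the segment. Steer from each segment to the next. Interrupt the procedure once, so as to be over $y$ at time $\ell$. Finally, let $L\to\infty$ so slowly that $qL=o(k)$.
\end{proof}

Write $V_j=V(j\eta)$ and $v_j=v(j\eta)$. In this section $R_j$ and $\Ric_j$ denote the curvature in the frame $V_j$, and $\mathcal R_j(w)=R_j(v_j,w)$.

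\subsection{The test function}

Let $\chi\geq0$ be a smooth radial cutoff on $\R^n$, equal to $1$ near the origin. Let $g_0,g_1,\dots$ be independent, with density $\varrho$ proportional to $\chi(g/\log k)^4e^{-|g|^2/2}$. Put $\psi_j=-\nabla\log\varrho(g_j)$. Both $g_j$ and $\psi_j$ are centered, the covariance of $g_j$ tends to $\Id$, and $\|\psi_j-g_j\|_4\to0$. Define $z_0=z_N=0$ and
\begin{equation}
z_{j+1}=\Big(\Id-\frac\eta\lambda\omega\Big)z_j+\frac{\sqrt\tau}\lambda g_j,\qquad0\leq j\leq N-2. \label{ar}
\end{equation}
Summing geometric series, we get for each $p<\infty$
\begin{equation}
|z_j|\leq C\frac{\sqrt\tau}\eta\log k=Ck^{-5/2}\log k,\qquad\|z_j\|_p\leq C_p(\ell\lambda)^{-1/2}=o(\eta). \label{size}
\end{equation}
Thus $r_j=\eta+|z_j|+|z_{j+1}|$ satisfies $\|r_j\|_p=O(\eta)$. All estimates in this section are uniform in $j$.

Let $\hat V_j=\Theta_{z_j}V_j$, and let $x_j$ be its base point. Let $\rho$ be the density of $(x_1,\dots,x_{N-1})$ on $M^{N-1}$, and let $\pi=\prod_jp_\tau(x_j,x_{j+1})/p_1(x,y)$. Our test function is
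\[
F=(\rho/\pi)^{1/2}(X_\tau,X_{2\tau},\dots,X_{1-\tau}).
\]
It is a smooth cylinder function, and $\E F^2=1$. Under $\nu=F^2\mu$, the points $X_{j\tau}=x_j$ are given by (\ref{ar}) and are joined by conditionally independent bridges. From now on norms refer to $\nu$, and $\E_j=\E_\nu[\,\cdot\,|\mathcal F_{j\tau}]$.

Let $B_j=\hat V_j^{-1}\exp_{x_j}^{-1}x_{j+1}$. Define rotations $S_j$, $T_j$, $\mathcal N_j$ by
\[
U_{j\tau}=\hat V_jS_j,\qquad\Theta_{B_j}\hat V_j=\hat V_{j+1}T_j,\qquad S_{j+1}=T_j\mathcal N_jS_j .
\]
Then $S_0=\Id$. Given the points $x_i$ and $\mathcal F_{j\tau}$, the rotation $\mathcal N_j$ satisfies (\ref{noise}) with right hand sides $C\tau r_j$.

The rotation $e^{\tau\Gamma}T_j$ is the holonomy of a small quadrilateral whose vertices are, to first order, $0$, $z_j$, $\eta v_j+z_{j+1}$ and $\eta v_j$. To second order, such a holonomy is the identity plus the curvature applied to the enclosed area. Taylor's formula therefore gives
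\begin{align}
B_j&=\eta v_j+z_{j+1}-z_j+O(r_j^2),\label{B}\\
T_j&=\Id-\tau\Gamma+\frac\eta2\mathcal R_j(z_j+z_{j+1})+\frac12R_j(z_{j+1},z_j)+O(r_j^3).\label{T}
\end{align}
The derivative of the last remainder with respect to $z_{j+1}$ is $O(r_j^2)$.

By (\ref{size}) and (\ref{B}), $\|B_j/\eta-v_j\|_p\to0$. By (\ref{equi}), $\tau\sum_j|v_j-e|^2\to0$. Jensen's inequality gives $\E_\nu\log\rho\geq-CN$. Hence, by (\ref{loc}),
\begin{equation}
\Ent_\mu(F^2)\geq\sum_j\frac{\E_\nu|B_j|^2}{2\tau}-CN\log N=\Big(\frac12+o(1)\Big)\ell^2. \label{entropy}
\end{equation}

\subsection{The motion of the frame}

Call an array of $\mathcal F_{(j+1)\tau}$-measurable variables $\epsilon_j$ \emph{negligible} if
\[
\|\E_j\epsilon_j\|_2=o(\tau),\qquad\|\epsilon_j\|_2=o(\sqrt\tau).
\]
We write $\equiv$ for equality up to such an array. By orthogonality, the partial sums of a negligible array tend to zero in $L^2$, uniformly. Bounded $\mathcal F_{j\tau}$-measurable factors preserve negligibility.

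For $j\leq N-2$, rewrite (\ref{T}) as
\[
T_j=\Id-\tau\Gamma+\eta\mathcal R_j(z_j)+\tfrac12R_j(\eta v_j-z_j,z_{j+1}-z_j)+O(r_j^3).
\]
By (\ref{ar}), the last two terms are $O(\eta\sqrt\tau)$ in $L^2$, and their conditional means are $O(\eta^3)=o(\tau)$ in $L^2$. Taking (\ref{noise}) into account, we obtain
\begin{equation}
S_{j+1}^\top=S_j^\top\big(\Id-\eta\mathcal R_j(z_j)+\tau\Gamma+\epsilon_j\big),\qquad\epsilon_j\equiv0,\quad\|\epsilon_j\|_2\leq C\sqrt{\tau\eta}. \label{S}
\end{equation}

Divide the indices into blocks of $k^{10}$ consecutive values. Since $k^{10}\eta^2\to0$, (\ref{S}) shows that $S_i-S_j\to0$ in $L^2$ for $i,j$ in the same block. The convergence also holds in $L^4$, as rotations are bounded. This yields an averaging rule. If the variables $Y_j$ are bounded in $L^4$, and their block averages converge in $L^2$ to a constant $\bar Y$, uniformly over the blocks, then
\begin{equation}
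\max_i\Big\|\tau\sum_{j<i}S_j^\top(Y_j-\bar Y)\Big\|_2\longrightarrow0. \label{avg}
\end{equation}

We remove the term $\eta\mathcal R_j(z_j)$ from (\ref{S}) with a corrector, a standard device in homogenization. Put
\[
\sigma_j=\frac\eta\lambda\sum_{i\geq j}\mathcal R_i\circ\Big(\Id-\frac\eta\lambda\omega\Big)^{i-j},\qquad\mathcal C_j=\lambda\sigma_j(z_j).
\]
The sum averages over a length of order $\lambda=k^2$ of the curve. So (\ref{equi}) gives $\sigma_j\to\sigma$ uniformly. By (\ref{ar}),
\[
\mathcal C_{j+1}-\mathcal C_j=-\eta\mathcal R_j(z_j)+\sqrt\tau\,\sigma_{j+1}(g_j).
\]
By (\ref{size}), $|\mathcal C_j|=o(1)$ and $|\mathcal C_{j+1}-\mathcal C_j|\leq C\sqrt\tau\log k$ pointwise. The products of $\mathcal C_{j+1}-\mathcal C_j$ with $\epsilon_j$ and with $\eta\mathcal R_j(z_j)$ are negligible. Hence, putting $\bar z_j=(\ell\lambda)^{1/2}z_j$,
\begin{multline}
S_{j+1}^\top(\Id-\mathcal C_{j+1})-S_j^\top(\Id-\mathcal C_j)\\
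\equiv S_j^\top\big(-\sqrt\tau\,\sigma(g_j)+\tau\Gamma+\tau\mathcal R_j(\bar z_j)\sigma(\bar z_j)\big). \label{corr}
\end{multline}

By (\ref{ar}), the covariance of $\bar z_j$ is $\frac12\omega^{-1}+o(1)$ for $j\geq k^9$. Also, quadratic forms in $\bar z_i$ and in $\bar z_j$ with bounded coefficients have covariance $O(e^{-c|i-j|/k^8})$. With (\ref{equi}), it follows that the block averages of $\mathcal R_j(\bar z_j)\sigma(\bar z_j)$ converge in $L^2$ to
\[
\frac12\sum_\alpha\bar R(e,\omega^{-1}e_\alpha)\sigma(e_\alpha)=\frac12\sum_\alpha\sigma(e_\alpha)^2 .
\]
Sum (\ref{corr}), apply the result to $e$, and use (\ref{avg}), (\ref{match}) and $\Gamma e=a/2$. We find, with an error that tends to zero in $L^2$ uniformly in $i<N$,
\begin{equation}
S_i^\top e=e+\sum_{j<i}S_j^\top\Big(-\sqrt\tau(\omega-\delta^2\omega^{-1})g_j+\frac\tau2\big(\overline{\Ric}\,e+a-a_\delta\big)\Big)+o(1). \label{frame}
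\end{equation}

\subsection{The energy}

Let $h$ vanish at times $0$ and $1$, and abbreviate $h_j=h(j\tau)$. We shall write
\[
D_h\log F^2=\ell\sum_{j<N}\big(\langle\alpha_j,h_{j+1}-h_j\rangle+\langle\zeta_j,h_j\rangle\big).
\]
Since $\sum_j(h_{j+1}-h_j)=0$, summation by parts then gives
\begin{equation}
|D\log F^2|^2\leq\ell^2\,\tau\sum_{i<N}\Big|\alpha_i-e-\sum_{j\leq i}\zeta_j\Big|^2. \label{dualnorm}
\end{equation}

\emph{The contribution of $\pi$.} Let $P_j$ be minus the gradient of $\log p_\tau(x_j,\cdot)$ at $x_{j+1}$, in the frame $\Theta_{B_j}\hat V_j$. By (\ref{loc}), $P_j=B_j/\tau+O(1)$. The gradient in the first variable, in the frame $\hat V_j$, is $P_j+O(r_j^2)$. Indeed, when both points move in parallel directions, the derivative of $d^2$ vanishes and that of $\vartheta_0=1+O(d^2)$ is $O(d^2)$; also $\tau\leq r_j^2$. Therefore
\[
-D_h\log p_\tau(x_j,x_{j+1})=\langle P_j,\mathcal N_jS_jh_{j+1}-S_jh_j\rangle+\langle O(r_j^2),h_j\rangle .
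\]
The contribution to $\alpha_j$ is $S_j^\top\mathcal N_j^\top P_j/\ell$, which is $S_j^\top v_j+o(1)$ in $L^2$. The contribution to $\zeta_j$ is $S_j^\top(\mathcal N_j-\Id)^\top P_j/\ell+O(r_j^2/\ell)$. It is negligible, by (\ref{noise}) and because $\eta^2/\ell=\tau\eta$.

\emph{The contribution of $\rho$.} Up to a constant, $\rho$ is $\prod_j\varrho(g_j)$ divided by the Jacobians of the exponential maps at the points $z_j$. The Jacobians contribute $O(|z_j|/\ell)$ to $\zeta_j$, and this is $o(\tau)$ in $L^2$ by (\ref{size}).

We have $D_hz_j=Q_jS_jh_j$, where $Q_j$ is the inverse differential of the exponential map in the frames $V_j$ and $\hat V_j$. Thus $Q_j=\Id+O(|z_j|^2)$, and its derivative in $z_j$ is $O(|z_j|)$. By (\ref{ar}),
\[
\frac1\ell D_h\log\varrho(g_j)=-\frac\lambda{\ell\sqrt\tau}\Big\langle\psi_j,\ Q_{j+1}S_{j+1}h_{j+1}-\Big(\Id-\frac\eta\lambda\omega\Big)Q_jS_jh_j\Big\rangle .
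\]
Here $\lambda/(\ell\sqrt\tau)=k^{-1/2}$, so the contribution to $\alpha_j$ tends to zero in $L^2$. The contribution to $\zeta_j$ is $S_j^\top$ times
\[
-\sqrt\tau\,Q_j^\top\omega\psi_j-k^{-1/2}\big(Q_{j+1}T_j(\mathcal N_j-\Id)\big)^\top\psi_j-k^{-1/2}(Q_{j+1}T_j-Q_j)^\top\psi_j .
\]
The first term is $\equiv-\sqrt\tau\,\omega g_j$. The second is negligible by (\ref{noise}). The third is $O(\eta^2)=o(\sqrt\tau)$ in $L^2$, but its conditional mean matters. By (\ref{T}) and (\ref{size}), the derivative of $Q_{j+1}T_j$ with respect to $z_{j+1}$, in the direction $e_\alpha$, is $\frac\eta2R_j(v_j,e_\alpha)+o(\eta)$ in $L^2$. Integrating by parts in $g_j$, we find that the conditional mean of the third term is
\[
-\frac1\ell\cdot\frac\eta2\sum_\alpha R_j(v_j,e_\alpha)^\top e_\alpha+o(\tau)=\frac\tau2\Ric_jv_j+o(\tau).
\]

We have shown that $\alpha_j=S_j^\top v_j+o(1)$ and, for $j\leq N-2$,
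\[
\zeta_j\equiv S_j^\top\Big(-\sqrt\tau\,\omega g_j+\frac\tau2\Ric_jv_j\Big).
\]
Each single $\zeta_j$, including $\zeta_{N-1}$, tends to zero in $L^2$. By (\ref{equi}) and (\ref{avg}), we may replace $\Ric_jv_j$ by $\overline{\Ric}\,e$ in the partial sums. Now subtract these sums from (\ref{frame}). The terms in $\omega g_j$ and in $\overline{\Ric}\,e$ cancel, and we are left with
\[
\alpha_i-e-\sum_{j\leq i}\zeta_j=S_i^\top(v_i-e)+\sum_{j<i}S_j^\top\Big(\sqrt\tau\,\delta^2\omega^{-1}g_j+\frac\tau2(a-a_\delta)\Big)+o(1).
\]
Since $\omega\geq\delta\,\Id$, the martingale on the right has $L^2$ norm at most $\delta\sqrt n+o(1)$. Thus (\ref{dualnorm}) gives
\[
4\,\E|DF|^2=\E_\nu|D\log F^2|^2\leq\big(\delta\sqrt n+|a-a_\delta|+o(1)\big)^2\ell^2 .
\]
If (iv) held, this estimate and (\ref{entropy}) would imply, as $k\to\infty$,
\[
2\leq C\big(\delta\sqrt n+|a-a_\delta|\big)^2,
\]
with $C$ the constant in (iv). This is false for small $\delta$. The proof of Theorem \ref{main} is complete.

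\section{Proof of Theorem \ref{holo}}

\textbf{(a)} This is the argument with marginals and point masses given at the start of Section \ref{alg}.

\textbf{(b) and (c)} The map $U\mapsto Ue$ sends the flow of $H_e$ to the geodesic flow. Under the image of $m$, the mean of $\Ric$ is $\tr\mathcal J_m$. If $M$ is K\"ahler, with complex structure $J$, then the mean of $\mathrm{Hol}$ is $\langle\mathcal J_mJe,Je\rangle$, and the mean of $\Ric-\mathrm{Hol}$ is the trace of $\mathcal J_m$ on $\{e,Je\}^\perp$. If one of these numbers is positive, then $\mathcal J_m$ has a positive eigenvalue. As in Lemma \ref{dual}, (\ref{meanric}) is equivalent to the positivity of the mean of $\Ric$ for all invariant measures. This proves sufficiency.

Conversely, let $G$ be $SO(n)$ or $U(n/2)$, and let $G_e$ be the stabilizer of $e$. The unit tangent bundle is $P/G_e$, and the action of $G_e$ commutes with the flow of $H_e$. Using Haar measure on the fibres, we lift any invariant measure of the geodesic flow to an invariant measure $m$ on $P$ for which $\mathcal J_m$ commutes with $G_e$. We always have $\mathcal J_me=0$. In the orthogonal case, $\mathcal J_m$ is scalar on $e^\perp$. In the unitary case, it is scalar on $\R Je$ and on $\{e,Je\}^\perp$. So (v) forces the stated inequalities.

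\textbf{(d)} By (a), we may assume that $M$ is irreducible. Let $m$ be the normalized volume of $M$ times Haar measure on the fibres of $P$. It is invariant under every $H_e$, since the fibre integral of $H_e\varphi$ is a divergence on $M$. The curvature tensor $\bar R=\int R_U\,dm$ is $G$-invariant and takes its values in $\mathfrak g$. By Cartan's construction it is the curvature tensor of a symmetric space (cf. \cite{Si}). By Schur's lemma this space is Einstein, and its constant has the sign of the total scalar curvature of $M$. If that sign is not positive, the symmetric space is flat or of noncompact type. Its sectional curvature is then nonpositive, so $\mathcal J_m\leq0$ and (v) fails. The assertion on Einstein manifolds follows from this and (b). \qed

\end{document}
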